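\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\begin{document}
\title{\bf DYNAMICAL SYSTEMS OF BERGMAN KERNELS AND A GIBBS STABLE FANO MANIFOLD WITHOUT K\"AHLER-EINSTEIN METRICS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We construct a Fano manifold which is Gibbs stable in the sense of Berman but carries no K\"ahler-Einstein metric. This disproves Berman's conjecture that Gibbs stability is equivalent to the existence of a unique K\"ahler-Einstein metric. The microscopic stability threshold of the example is computed exactly at every large level $k$. It equals $1+c_0k^{-2}+O(k^{-3})$ with $c_0>0$.

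The proof rests on a local criterion for a Slater determinant to have KLT singularities, which we obtain from a dynamical system of Bergman kernels.
\end{abstract}
\tableofcontents

\section{Introduction}

In \cite{B1}, Berman proposed to construct the K\"ahler-Einstein metric of a Fano manifold $X$ by sampling points. A basis of $H^0(X,-kK_X)$ determines a Slater determinant $D_k$ on a large power of $X$, and $|D_k|^{-2/k}$ is a measure, canonical up to a constant factor. One calls $X$ Gibbs stable if this measure is finite for every large $k$. Berman conjectured that this happens exactly when $X$ has a unique K\"ahler-Einstein metric.

The passage from Gibbs stability to K\"ahler-Einstein metrics is known when the integrals converge with a margin. If the margin is independent of $k$, then $X$ is K-stable by Fujita \cite{F} and uniformly K-stable by Fujita-Odaka \cite{FO}. Berman \cite{B2} gave an analytic proof that the metric exists in this case. Andreasson, Berman and Svensson \cite{ABS} showed that a margin $C/k$ suffices, for a suitable constant $C$. For log Fano curves no margin is needed \cite{B3}. In higher dimension the question remained open. The main obstacle is that upper bounds for the integrals have been very hard to obtain; see the examples in \cite{ABS}, and also \cite{XZ}.

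Our aim is to show that the margin cannot be dropped. We find a strictly K-semistable Fano manifold with a degeneration whose Donaldson-Futaki invariant vanishes, while the next term of the weight polynomial has the stabilizing sign. We then prove that this one term decides Gibbs stability. Lower order terms of the weight polynomial also underlie the example of Ono-Sano-Yotsutani \cite{OSY} on asymptotic Chow stability.

The analytic method has some resemblance to that of Tsuji \cite{T}. He reaches K\"ahler-Einstein currents on KLT pairs through dynamical systems of Bergman kernels, in which each kernel defines the next inner product. The whole system is then controlled by a telescoping estimate and a dimension count. Here each step of the system adds a point of $X$ to the inner product, and the telescoping quantity is its determinant. As in \cite{T}, certain Bergman kernels serve as weights for a second family of Bergman kernels, which in our case has a fixed level. The idea of reducing a function of many variables to a few parameters is familiar from nonlinear large deviations \cite{CD}.

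The article is arranged as follows. The rest of this section states the results. Section 2 studies the dynamical system. Section 3 derives the local criterion. Section 4 constructs the Fano manifold, and Section 5 computes its thresholds.
\vspace{4mm}

\noindent{\bf Notations}
\begin{itemize}
\item Valuations are divisorial, and $A(v)$ is the log discrepancy of $v$.

\item Let $L$ be an ample line bundle on a KLT projective variety $Z$. We put $R_k=H^0(Z,kL)$ and $N=N_k=\dim R_k$. For a basis $s_1,\dots,s_N$ of $R_k$, the {\bf Slater determinant} on $Z^N$ is
\[
D_k(x_1,\dots,x_N)=\det\big(s_j(x_i)\big).
\]
We set $\gamma_k=\operatorname{lct}(Z^N;\frac1k\dv D_k)$. On a Fano variety we always take $L=-K_Z$.

\item $S_k(v)$ is the maximum of $\frac1{kN}\sum_j v(s_j)$ over all bases of $R_k$. We put $S(v)=\lim S_k(v)$, $\delta_k=\inf_v A(v)/S_k(v)$ and $\delta=\lim\delta_k$ (\cite{FO,BJ}).

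\item A basis is {\bf compatible} with a filtration if each step of the filtration is spanned by a part of the basis. Any two filtrations of a finite dimensional space have a common compatible basis (cf.\ \cite{AZ}).

\item {\bf Inversion of adjunction} means the following \cite[Theorem 5.50]{KM}. Let $H$ be a normal Cartier divisor on a normal $\mathbb{Q}$-Gorenstein variety $Y$, and let $\Gamma\geq0$ be a $\mathbb{Q}$-Cartier divisor not containing $H$. If $(H,\Gamma|_H)$ is KLT at $x$, then $(Y,H+\Gamma)$ is PLT near $x$.

\item The {\bf Bergman kernel} of an inner product on a space of sections is $\sum_j|s_j|^2$, where $\{s_j\}$ is an orthonormal basis.

\item $\langle f\rangle_Q$ is the mean value of $f$ on $Q$.
\end{itemize}

\subsection{Gibbs stability}

The measure $|D_k|^{-2/k}$ is finite if and only if $\gamma_k>1$. So a Fano manifold is {\bf Gibbs stable} if $\gamma_k>1$ for all large $k$. It is {\bf uniformly Gibbs stable} if $\liminf\gamma_k>1$. One always has $\gamma_k\leq\delta_k$ (\cite{FO}).

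\begin{conjecture}[Berman \cite{B1}, {\cite[Conjectures 1.1 and 1.2]{B3}}]\label{conj}
For a Fano manifold $X$ the following are equivalent: $X$ is Gibbs stable; $X$ has a unique K\"ahler-Einstein metric; $X$ is K-stable. \fbox{}
\end{conjecture}

\begin{theorem}\label{main}
There exists a Fano manifold $X$ with the following properties.
\begin{enumerate}
\item[(1)] $X$ has no K\"ahler-Einstein metric.
\item[(2)] There is a constant $c_0>0$ such that, for all large $k$,
\[
\gamma_k(X)=\delta_k(X)=1+c_0k^{-2}+O(k^{-3}).
\]
\end{enumerate}
In particular $X$ is Gibbs stable, and Conjecture \ref{conj} is false. \fbox{}
\end{theorem}

Since $\delta(X)=1$, the example is K-semistable. It is neither K-stable nor uniformly Gibbs stable. A Gibbs stable manifold has no holomorphic vector fields (see \cite[Section 1.2]{B3}). Hence $X$ also refutes the equivalence of Gibbs polystability and uniform Gibbs polystability in \cite[Conjecture 1.1]{ABS}, about which those authors had expressed some doubt.

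The example does not contradict the uniform version of Conjecture \ref{conj}. Its dimension is enormous, and we have made no attempt to reduce it.

\subsection{Singularities of Slater determinants}

By a complete flag of $R_k$ we mean a chain $R_k=F_1\supset\cdots\supset F_N$ with $\dim F_j=N-j+1$. The following criterion lets us divide the points into two groups, and divide the sections accordingly.

\begin{theorem}\label{crit}
Let $L$ be an ample line bundle on a KLT projective variety $Z$, and let $0<\gamma<\gamma'$. There exists $k_0$ with the following property.

Let $k\geq k_0$, let $x^0\in Z^N$, and let $\{1,\dots,N\}=I_1\sqcup I_2$ with both parts nonempty. Suppose that for every complete flag $F_\bullet$ of $R_k$ there are nonzero sections $s_j\in F_j$ and a partition $\{1,\dots,N\}=J_1\sqcup J_2$, with $|J_\alpha|=|I_\alpha|$, such that
\[
\Big(Z,\ \frac{\gamma'}{k|J_\alpha|}\sum_{j\in J_\alpha}\dv s_j\Big)
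\]
is KLT at $x^0_i$ for all $i\in I_\alpha$ and $\alpha=1,2$. Then $(Z^N,\frac\gamma k\dv D_k)$ is KLT at $x^0$. \fbox{}
\end{theorem}

\section{Dynamical systems of Bergman kernels}

In this section we show that a Slater determinant is very rarely much smaller than its supremum over a small neighbourhood.

Let $(Z,L)$ be as in Theorem \ref{crit}, with $n=\dim Z$. We work on a fixed log resolution $\tilde Z$. Fix a smooth metric on $L$ with semipositive curvature $\theta$, and a Riemannian metric on $\tilde Z$ whose volume form $dV$ has mass one. Let $\|\cdot\|$ be the $L^2$-norm on $R_k$. We form $D_k$ with an orthonormal basis, and put
\[
u=\frac1k\log|D_k|^2,\qquad \Prob=dV^{\otimes N}.
\]

We use a parameter $t$ and the radius $\varrho=e^{-t}$. The parameter $t$ is always taken large after all other parameters, including $k$, have been fixed. The letter $C$ denotes constants which may depend on these other parameters. They never depend on $t$, or on the variable points, sections and functions.

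\subsection{A local estimate}

Let $\mathcal P$ be the set of $\theta$-plurisubharmonic functions $\phi$ with $0\leq\sup\phi\leq1$. For large $k$, the Bergman kernel $K_F$ of any nonzero subspace $F\subset(R_k,\|\cdot\|)$ satisfies $\frac1k\log K_F\in\mathcal P$. Indeed $\int K_F\,dV\geq1$, and the mean value inequality bounds $K_F$ by a polynomial in $k$.

By \cite{Ti} there is $\alpha_0>0$ such that $\int e^{-\alpha_0\phi}dV$ is bounded on $\mathcal P$. Jensen's inequality then gives a constant $C_1\geq1$, independent of $k$, with
\begin{equation}\label{mean}
\langle\phi\rangle_{B(y,\varrho)}\geq-C_1t\qquad(\phi\in\mathcal P,\ y\in\tilde Z).
\end{equation}

Choose a maximal $\varrho$-separated subset of $\tilde Z$, and divide $\tilde Z$ into the corresponding Voronoi cells. There are at most $Ce^{2nt}$ cells. A cell $Q$ with centre $y_Q$ contains $B(y_Q,\varrho/2)$ and lies in the closure of $B_Q=B(y_Q,\varrho)$. For $x\in\tilde Z^N$ let $Q(x)$ be the product of the cells containing $x_1,\dots,x_N$.

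We say that $\phi\in\mathcal P$ is {\bf $\nu$-regular} if $\sup_{B_Q}\phi\geq-\nu t$ for every cell $Q$. By (\ref{mean}), every element of $\mathcal P$ is $C_1$-regular.

\begin{lemma}\label{local}
Let $\nu>0$ and let $\phi\in\mathcal P$ be $\nu$-regular. Then for every cell $Q$,
\[
\Big\langle\exp\Big(\frac1{4\nu}\big(\sup_{B(y_Q,2\varrho)}\phi-\phi\big)\Big)\Big\rangle_Q\leq C .
\]
In particular every $\theta$-plurisubharmonic function $\phi$ satisfies
\begin{equation}\label{harnack}
\sup_{B(y_Q,2\varrho)}\phi\leq\langle\phi\rangle_Q+C.\quad\fbox{}
\end{equation}
\end{lemma}

\noindent{\em Proof}. Take coordinates $z$ centred at $y_Q$ and defined on the unit ball, with bounds independent of $Q$. Add to $\phi$ a local potential of $\theta$ of size $O(|z|)$, to get a plurisubharmonic function $g$. Choose $\varrho'$, a fixed multiple of $\varrho$, with $B(y_Q,2\varrho)\subset\{|z|<\varrho'\}$.

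The function $M(s)=\sup_{|z|\leq e^s}g$ is convex and increasing. We have $M(0)\leq C$ and $M(\log\varrho')\geq-\nu t-C$. Hence for large $t$,
\[
M(\log5\varrho')-M(\log\varrho')\leq\log5\cdot\frac{\nu t+C}{t-C}<4\nu .
\]
Take $z_0$ with $|z_0|\leq\varrho'$ and $g(z_0)=M(\log\varrho')$. The function $(g-g(z_0))/4\nu$ vanishes at $z_0$ and is less than $1$ on $\{|z-z_0|<4\varrho'\}$. By \cite[Theorem 4.4.5]{H}, the mean of $e^{(g(z_0)-g)/4\nu}$ on $\{|z-z_0|<2\varrho'\}$ is bounded by a constant depending only on $n$. This ball contains $Q$ and has comparable volume, so the first assertion follows.

For (\ref{harnack}), normalize $\phi$, take $\nu=C_1$ and apply Jensen's inequality. q.e.d.

\subsection{Sections through random points}

\begin{proposition}\label{dyn}
For every $\nu\in(0,1)$ there is $c>0$ such that the following holds for all large $k$. Outside a set of $(x_1,\dots,x_{N-1})$ of probability at most $Ce^{-cNt}$, the function $\frac1k\log|s|^2$ is $\nu$-regular for every $s\in R_k$ with $\|s\|=1$ which vanishes at $x_1,\dots,x_{N-1}$. \fbox{}
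\end{proposition}

\noindent{\em Proof}. Fix a cell $Q$. We define inner products on $R_k$ by
\[
h_0(s)=e^{-k\nu t}\|s\|^2+\langle|s|^2\rangle_{B_Q},\qquad h_j(s)=h_{j-1}(s)+|s(x_j)|^2 .
\]
Let $K_j$ be the Bergman kernel of $h_j$. It depends only on $x_1,\dots,x_j$. Since $h_j-h_{j-1}$ has rank one, we obtain the telescoping identity
\begin{equation}\label{tele}
\prod_{j=1}^{N-1}\big(1+K_{j-1}(x_j)\big)=\frac{\det h_{N-1}}{\det h_0},
\end{equation}
where determinants are taken with respect to $\|\cdot\|^2$.

Clearly $\det h_{N-1}\leq C$. To bound $\det h_0$ from below, put $l=\lfloor\nu k/2C_1\rfloor$. Since $(k-l)L$ is base point free, there is $s_1\in R_{k-l}$ with $|s_1|\leq1$ on $\tilde Z$ and $|s_1|\geq C^{-1}$ on $B_Q$. For $\sigma\in R_l$, (\ref{mean}) and Jensen's inequality give
\[
\langle|s_1\sigma|^2\rangle_{B_Q}\geq C^{-1}e^{-C_1lt}\|\sigma\|^2\geq C^{-1}e^{-k\nu t/2}\|s_1\sigma\|^2 .
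\]
Thus $N_l$ eigenvalues of $h_0$ are at least $C^{-1}e^{-k\nu t/2}$, and all of them are at least $e^{-k\nu t}$. Therefore the product (\ref{tele}) is at most $Ce^{k\nu t(N-N_l/2)}$.

Now suppose that a unit section $s$ vanishes at $x_1,\dots,x_{N-1}$ and satisfies $|s|^2\leq e^{-k\nu t}$ on $B_Q$. Then $h_j(s)\leq2e^{-k\nu t}$ for all $j\leq N-1$. The extremal property of Bergman kernels gives $\sup K_j\geq\frac12e^{k\nu t}$. Put
\[
\chi_j=\frac1k\log\frac{K_j}{\sup K_j}\in\mathcal P .
\]
Then (\ref{tele}) yields
\begin{equation}\label{drop}
\sum_{j=1}^{N-1}\chi_{j-1}(x_j)\leq C-\nu t\,(N_l/2-1).
\end{equation}
On the other hand, integrating in $x_{N-1},\dots,x_1$ in this order shows that $\exp(-\alpha_0\sum_j\chi_{j-1}(x_j))$ has expectation at most $C$. So (\ref{drop}) has probability at most $Ce^{-\alpha_0\nu t(N_l/2-1)}$.

Finally we sum over the cells. Since $N_l/N$ has a positive limit, there is $c>0$ with $\alpha_0\nu(N_l/2-1)-2n\geq cN$ for all large $k$. q.e.d.

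\subsection{Perturbation of the Slater determinant}

\begin{proposition}\label{pert}
Let $\nu,c,k$ be as in Proposition \ref{dyn}. Then for every $\lambda>0$,
\[
\Prob\Big\{x:\ u(x)\leq\sup_{Q(x)}u-\lambda\Big\}\leq C\big(e^{-cNt}+e^{-\lambda/8\nu}\big).\quad\fbox{}
\]
\end{proposition}

\noindent{\em Proof}. Let $\mathcal F_j$ be the $\sigma$-algebra generated by $Q(x)$ and $x_1,\dots,x_j$, and put $u_j=\E[u|\mathcal F_j]$. Given $\mathcal F_j$, the remaining points are independent and uniformly distributed in their cells. We have $u_N=u$. Applying (\ref{harnack}) to one variable after another gives $u_0\geq\sup_{Q(x)}u-C$.

Fix $j$, and let $Q$ be the cell of $x_j$. For almost every value $x'$ of the other variables, $D_k$ as a function of $x_j$ is a nonzero multiple of a unit section $s$ vanishing at the other $N-1$ points. Put
\[
\phi_{x'}=\frac1k\log|s|^2,\qquad\Delta_{x'}=\sup_Q\phi_{x'}-\phi_{x'} .
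\]
Let $\nu_{x'}=\nu$ if $\phi_{x'}$ is $\nu$-regular, and $\nu_{x'}=C_1$ otherwise.

Denote by $\E'$ the average over $x_{j+1},\dots,x_N$ in their cells, and put $\bar\nu_j=\E'\nu_{x'}$. This is $\mathcal F_{j-1}$-measurable. By Proposition \ref{dyn} and Markov's inequality,
\begin{equation}\label{bad}
\Prob\{\bar\nu_j>2\nu\}\leq Ce^{-cNt}.
\end{equation}
We have $u_{j-1}-u_j\leq\E'\Delta_{x'}(x_j)$, and $\Delta_{x'}\geq0$ on $Q$. By convexity,
\[
\exp\Big(\frac{\E'\Delta_{x'}}{4\bar\nu_j}\Big)\leq\E'\Big[\frac{\nu_{x'}}{\bar\nu_j}\exp\Big(\frac{\Delta_{x'}}{4\nu_{x'}}\Big)\Big].
\]
So Lemma \ref{local} gives $\E[e^{(u_{j-1}-u_j)/8\nu}|\mathcal F_{j-1}]\leq C$ on $\{\bar\nu_j\leq2\nu\}$.

Taking conditional expectations successively, we see that the integral of $e^{(u_0-u)/8\nu}$ over $\bigcap_j\{\bar\nu_j\leq2\nu\}$ is at most $C$. The proposition follows from Markov's inequality and (\ref{bad}). q.e.d.

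\section{The local criterion}

In this section we prove Theorem \ref{crit}, keeping the notation of Section 2. For a function $\psi$ we write $\hat\psi(y)=\sup_{B(y,\varrho)}\psi$. For a complete flag $F_\bullet$ we put $\psi_j=\frac1k\log K_{F_j}$. Thus $\psi_1\geq\cdots\geq\psi_N$, and all these functions lie in $\mathcal P$.

\subsection{A flag attached to a configuration}

We use the following theorem of Gurvits \cite{G}. If $A_1,\dots,A_N$ are semipositive hermitian $N\times N$ matrices with $\operatorname{tr}A_i=1$ and $\sum A_i=\mathrm{Id}$, then the coefficient of $c_1\cdots c_N$ in $\det(\sum c_iA_i)$ is at least $N!/N^N$. The scaling argument below follows \cite{GS}.

\begin{lemma}\label{flag}
For every $x\in\tilde Z^N$ there is a complete flag such that, for every permutation $\sigma$ of $\{1,\dots,N\}$,
\[
\sum_i\hat\psi_{\sigma(i)}(x_i)\leq\sup_{Q(x)}u+C.\quad\fbox{}
\]
\end{lemma}

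\noindent{\em Proof}. Let $Q_i$ be the cell of $x_i$, and let $G_i$ be the positive definite Gram matrix of the inner product $\langle|s|^2\rangle_{Q_i}$. By the Cauchy-Binet formula, the coefficient of $c_1\cdots c_N$ in $\det(\sum c_iG_i)$ is $\langle|D_k|^2\rangle_{Q(x)}$.

The function $\det(\sum c_iG_i)/\prod c_i$ is homogeneous of degree zero and tends to infinity at the boundary of the standard simplex. So it has a minimum on $\{c_i>0\}$. At the minimum put $G=\sum c_iG_i$, and let $K_G$ be the Bergman kernel of $G$. The critical point equations are
\[
c_i^{-1}=\operatorname{tr}(G^{-1}G_i)=\langle K_G\rangle_{Q_i}.
\]
Gurvits' theorem, applied to $A_i=c_iG^{-1/2}G_iG^{-1/2}$, gives
\begin{equation}\label{gurvits}
\det G\cdot\prod_i\langle K_G\rangle_{Q_i}\leq e^N\langle|D_k|^2\rangle_{Q(x)} .
\end{equation}

Let $\lambda_1\geq\cdots\geq\lambda_N$ be the eigenvalues of $G$. Let $F_j$ be spanned by the eigenvectors belonging to $\lambda_j,\dots,\lambda_N$. Then $K_{F_j}\leq\lambda_jK_G$. Hence $\prod_i\langle K_{F_{\sigma(i)}}\rangle_{Q_i}$ is at most the left hand side of (\ref{gurvits}). Finally, (\ref{harnack}) and Jensen's inequality give $\hat\psi_j(x_i)\leq\frac1k\log\langle K_{F_j}\rangle_{Q_i}+C$. q.e.d.

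\subsection{Bergman kernels of fixed level}

The next lemma is a form of Demailly's approximation \cite[Chapter 14]{De}.

\begin{lemma}\label{level}
There are an integer $m_0$ and a nonzero section $s_0$ of a smooth hermitian line bundle on $\tilde Z$ with the following property. Let $m\geq1$, and let $\mathbf e$ be a column vector formed by a basis of $R_{m+m_0}$. For a square matrix $\Lambda$ put $g_\Lambda=\frac1m\log|\Lambda\mathbf e|^2$. Then for each $\psi\in\mathcal P$ there is a matrix $\Lambda$ with $|\Lambda|\leq C$ and
\begin{equation}\label{lower}
g_\Lambda\geq\psi+\tfrac1m\log|s_0|^2-C,
\end{equation}
such that every $\Lambda'$ with $|\Lambda'-\Lambda|\leq e^{-C_1mt}$ satisfies
\begin{equation}\label{upper}
g_{\Lambda'}\leq\hat\psi+2nt/m+C.\quad\fbox{}
\end{equation}
\end{lemma}

\noindent{\em Proof}. Fix a sufficiently positive hermitian line bundle $P$ on $\tilde Z$. Let $K$ be the Bergman kernel of the space of sections $\sigma$ of $mL+P$ with $\int|\sigma|^2e^{-m\psi}dV<\infty$. The Ohsawa-Takegoshi theorem for a point gives $K\geq C^{-1}e^{m\psi}$. The mean value inequality gives $K\leq C$ and $K\leq C\varrho^{-2n}e^{m\hat\psi}$.

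Since $L$ is big on $\tilde Z$, some $m_0L-P$ has a nonzero section $s_0$. Multiplication by $s_0$ maps the sections of $mL+P$ into $R_{m+m_0}$. Hence $|s_0|^2K=|\Lambda\mathbf e|^2$ for a bounded matrix $\Lambda$, and (\ref{lower}) holds. Lastly $|\Lambda'\mathbf e|^2\leq2|\Lambda\mathbf e|^2+Ce^{-2C_1mt}$, and $\hat\psi\geq-C_1t$ by (\ref{mean}). This gives (\ref{upper}). q.e.d.

\subsection{Proof of Theorem \ref{crit}}

Let $\mu$ be the measure on $\tilde Z$ defined by a smooth metric on $K_Z$. A pair on $Z$ is KLT at a point if and only if the corresponding negative power of the defining functions is $\mu$-integrable near the preimage of that point. The same holds on products. Since $Z$ is KLT, the density of $\mu$ is in $L^{q/(q-1)}$ for some $q>1$. Hence every measurable set $\mathcal A$ satisfies
\begin{equation}\label{holder}
\mu^{\otimes N}(\mathcal A)\leq C\,\Prob(\mathcal A)^{1/q}.
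\end{equation}

Fix $\gamma_1\in(\gamma,\gamma')$ and $\epsilon>0$ with $\gamma_2:=\gamma_1(1-3\epsilon)-\epsilon>\gamma$. We choose the remaining parameters in the following order.
\begin{enumerate}
\item[(a)] Take $\nu\in(0,1)$ with $\nu\leq\epsilon/8q\gamma_2$. Let $c$ be given by Proposition \ref{dyn}, and put $\xi=\max(1,q\gamma_2/c)$.
\item[(b)] Take an integer $n_0\geq2C_1\xi/\epsilon$.
\item[(c)] Take $m\geq2n\xi/\epsilon$ so large that $|s_0|^{-2\gamma_1\gamma'/(m(\gamma'-\gamma_1))}$ is $\mu$-integrable. Put $d=N_{m+m_0}$.
\item[(d)] Take $k_0$ so large that, for $k\geq k_0$, the results of Section 2 apply and $\epsilon N\geq2n_0d^2C_1m\xi$ and $N\geq n_0$.
\end{enumerate}
Let $k\geq k_0$, and put $\ell=\lceil N/n_0\rceil$. For $1\leq j\leq N$ let $[j]$ be the largest integer at most $j$ which is congruent to $1$ modulo $\ell$. It takes at most $n_0$ values.

Let $\mathbf\Lambda=(\Lambda_{[j]})$ denote a tuple of $d\times d$ matrices indexed by these values. For a partition $J=(J_1,J_2)$ with $|J_\alpha|=|I_\alpha|$ we set
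\[
G_J(\mathbf\Lambda,x)=\sum_{\alpha=1,2}\ \sum_{i\in I_\alpha}\frac1{|J_\alpha|}\sum_{j\in J_\alpha}g_{\Lambda_{[j]}}(x_i).
\]

\noindent{\em Step 1: a finite integral.} Let $\Sigma$ be the set of tuples which satisfy the bound $|\Lambda_{[j]}|\leq C$ and the inequality (\ref{lower}) with $\psi=\psi_{[j]}$, for some complete flag. The constants are those of Lemma \ref{level}. The flag variety is compact and $K_{F_j}$ depends continuously on the flag. So $\Sigma$ is compact. It does not depend on $t$.

Let $\mathbf\Lambda^0\in\Sigma$. Choose a corresponding flag, and let $J$ and $s_j$ be given by the hypothesis of the theorem. Up to additive constants, $\psi_{[j]}\geq\psi_j\geq\frac1k\log|s_j|^2$. So (\ref{lower}), (c) and H\"older's inequality show that $e^{-\gamma_1G_J(\mathbf\Lambda^0,\cdot)}$ is $\mu^{\otimes N}$-integrable near the preimage of $x^0$.

The function $G_J$ is a positive combination of logarithms of norms of ideals on the product of $Z^N$ with the affine space of tuples. We may decrease $\gamma'$ and choose $\gamma_1$ rational, replace these ideals by general members, and apply inversion of adjunction along the coordinates of the affine space. It follows that $e^{-\gamma_1G_J}$ is integrable in both variables near $(\mathbf\Lambda^0,x^0)$.

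By compactness there are finitely many open sets $\mathcal N_l$ covering $\Sigma$, partitions $J^l$, and a neighbourhood $U$ of the preimage of $x^0$, such that
\begin{equation}\label{finite}
\sum_l\int_U\int_{\mathcal N_l}e^{-\gamma_1G_{J^l}(\mathbf\Lambda,x)}\,d\mathbf\Lambda\,d\mu^{\otimes N}(x)<\infty .
\end{equation}

\noindent{\em Step 2: small values of $u$.} Let $T$ be large and put $t=\xi T$. We apply Proposition \ref{pert} with $\lambda=\epsilon NT$, together with (a) and (\ref{holder}). Outside a set of $\mu^{\otimes N}$-measure at most $Ce^{-\gamma_2NT}$, the inequality $u(x)\leq-NT$ implies
\[
\sup_{Q(x)}u\leq-(1-\epsilon)NT .
\]
Let $x$ satisfy this last inequality, and take the flag of Lemma \ref{flag}.

For a permutation $\sigma$ define $\sigma'(i)\equiv\sigma(i)-\ell$ modulo $N$. If $\sigma(i)>\ell$, then $\sigma'(i)\leq[\sigma(i)]$, so $\psi_{[\sigma(i)]}\leq\psi_{\sigma'(i)}$. For the other $\ell\leq2N/n_0$ indices, (\ref{mean}) gives $\hat\psi_{[\sigma(i)]}\leq\hat\psi_{\sigma'(i)}+1+C_1t$. Lemma \ref{flag} for $\sigma'$, together with (b), yields
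\[
\sum_i\hat\psi_{[\sigma(i)]}(x_i)\leq-(1-2\epsilon)NT+C .
\]

Let $\mathbf\Lambda\in\Sigma$ be the tuple attached to the functions $\psi_{[j]}$ by Lemma \ref{level}. Given a partition $J$, we average the last inequality over all $\sigma$ with $\sigma(I_\alpha)=J_\alpha$. By (\ref{upper}) and (c),
\[
G_J(\mathbf\Lambda',x)\leq-(1-3\epsilon)NT+C
\]
for {\em every} $J$ and every $\mathbf\Lambda'$ within distance $e^{-C_1mt}$ of $\mathbf\Lambda$. For large $T$ this ball lies in one of the $\mathcal N_l$. By (d) its volume is at least $C^{-1}e^{-\epsilon NT}$. Therefore
\[
\sum_l\int_{\mathcal N_l}e^{-\gamma_1G_{J^l}(\mathbf\Lambda',x)}d\mathbf\Lambda'\geq C^{-1}e^{\gamma_2NT}.
\]

Comparing with (\ref{finite}), we conclude that
\[
\mu^{\otimes N}\big(U\cap\{u\leq-NT\}\big)\leq Ce^{-\gamma_2NT}
\]
for all large $T$. Since $\gamma<\gamma_2$, the function $e^{-\gamma u}$ is integrable on $U$. This completes the proof of Theorem \ref{crit}. q.e.d.

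\section{Construction of the Fano manifold}

\subsection{The manifold and its degeneration}

Put $a=4096$, and define
\[
\Phi(z)=\int_0^1y\Big(1-\frac yz\Big)^ady,\qquad\kappa=\Phi(2)=\frac{4-(a+3)2^{-a}}{(a+1)(a+2)} .
\]
The $2$-adic valuation of $\kappa$ is $-a-1$, which is odd. Writing $\kappa=\kappa_1/\kappa_2$ in lowest terms, we see that $\kappa_1\kappa_2$ is not a square. So Pell's equation $x^2-4\kappa_1\kappa_2j^2=1$ has arbitrarily large solutions, and $x$ is odd in each of them. We set $p=(x-3)/2$ and $r=\kappa_1j$ for a solution with $p\geq a$. Then
\begin{equation}\label{pell}
r^2=\kappa\,(p+1)(p+2).
\end{equation}
Let $b\geq a$ be an integer, to be chosen large in Lemma \ref{weight}.

Let $f(y_0,\dots,y_{p+1})$ be a general form of degree $2(p+1-r)$. For $\tau\in\C$ put
\[
Y_\tau=\{\zeta^2=f(\tau y_0,y_1,\dots,y_{p+1})\}\subset\PP(1,\dots,1,p+1-r).
\]
This is a double cover of $\PP^{p+1}$, and $-K_{Y_\tau}=(r+1)H_1$, where $H_1$ is the hyperplane class. The divisor $V_1=\{y_0=0\}$ is smooth and independent of $\tau$, and $-K_{V_1}=rH_1$. For $\tau\neq0$ the variety $Y_\tau\simeq Y_1$ is smooth. The variety $Y_0$ is the projective cone over $(V_1,H_1)$, and its vertex $o$ is its only singular point. It is Gorenstein and KLT. Its standard resolution has exceptional divisor $V_1$, with log discrepancy $r$.

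Let $W$ be the double cover of $\PP^a\times\PP^b$ branched along a smooth divisor of bidegree $(2a-2,2b)$. Then $-K_W=2H_2+H_3$, where $H_2$ and $H_3$ are the two hyperplane classes. Put $V=V_1\times W$. Let $\beta$ be a general bilinear form in $(y_1,\dots,y_{p+1})$ and the coordinates $(z_0,\dots,z_a)$ of $\PP^a$. By Bertini's theorem, $\Xi=\{\beta=0\}\subset V$ is smooth. We define
\[
X_\tau=\text{the blowing up of }Y_\tau\times W\text{ along }\Xi=\{y_0=\beta=0\},\qquad X=X_1 .
\]
These varieties form a flat family $\mathcal X\to\C$. The manifold $X$ has dimension $n=p+1+a+b$. The fibre $X_0$ is KLT, with $\Sing X_0=\{o\}\times W$.

On $\mathcal X$ write $y_0=e\varepsilon$ and $\beta=e'\varepsilon$, where $\varepsilon$ defines the exceptional divisor $G$. The sections $e$ and $e'$ have no common zero. The divisor $E=\{e=0\}\subset X_\tau$ is the strict transform of $V$, and is isomorphic to $V$. Note that $\Sing X_0\subset\{e'=0\}$. With $M=rH_1+2H_2+H_3$ we have
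\[
L=-K_{X_\tau}=E+M=(rH_1+H_2+H_3)+(H_1+H_2-G).
\]
The first bracket is the pullback of an ample class on $Y_\tau\times W$. The second is base point free and relatively ample over $Y_\tau\times W$. So every $X_\tau$ is Fano, and $\mathcal X$ is a special test configuration of $X$.

For $-k\leq i\leq kr$ put $i_\pm=\max(\pm i,0)$ and
\[
R_{k,i}=H^0\big(V,(kr-i_+)H_1+(2k-i_-)H_2+kH_3\big).
\]
We lift sections from $V$ to $Y_\tau\times W$ by writing them as polynomials of degree at most one in $\zeta$ which do not involve $y_0$.

\begin{lemma}\label{basis}
Let $\sigma$ run over bases of all the spaces $R_{k,i}$. Then the sections
\begin{equation}\label{sections}
y_0^{k+i}\beta^{i_-}\sigma
\end{equation}
give a basis of $H^0(X_\tau,kL)$ for every $\tau$. This basis is compatible with $\ord_E$, and (\ref{sections}) has order $k+i$. Under the isomorphism $\mathcal X|_{\C^*}\simeq X\times\C^*$, the section of $-kK_{\mathcal X/\C}$ given by (\ref{sections}) is $\tau^{-i}$ times the corresponding section of $-kK_X$. \fbox{}
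\end{lemma}

\noindent{\em Proof}. The sections of $kL$ are the sections of $k(M+H_1)$ on $Y_\tau\times W$ which lie in $(y_0,\beta)^k$. Suppose that such a section is $y_0^js'$ with $s'|_V\neq0$. If $j<k$, then $s'|_V$ is divisible by $\beta^{k-j}$. So in all cases we can increase $j$ by subtracting a combination of the sections (\ref{sections}) with $i=j-k$. This proves the first two assertions.

The isomorphism with $X\times\C^*$ replaces $y_0$ by $\tau y_0$. It multiplies (\ref{sections}) by $\tau^{k+i}$. It multiplies by $\tau$ the standard generator of $K_{Y_\tau}+(r+1)H_1$, which is the contraction of $\zeta^{-1}dy_0\wedge\cdots\wedge dy_{p+1}$ with the Euler field. The last assertion follows. q.e.d.

\subsection{The weight polynomial}

Put $w_k=\sum_ii\dim R_{k,i}$. Up to sign this is the total weight of the test configuration. For large $k$ it is a polynomial in $k$. By Lemma \ref{basis},
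\begin{equation}\label{SE}
S_k(\ord_E)=1+\frac{w_k}{kN}.
\end{equation}

\begin{lemma}\label{weight}
If $b$ is sufficiently large, then $w_k$ has degree $n-1$ and negative leading coefficient. \fbox{}
\end{lemma}

\noindent{\em Proof}. We have $w_k=\dim R_{k,0}\cdot(\kappa_k^+-\kappa_k^-)$, where
\[
\kappa_k^+=\sum_{i=1}^{kr}i\,\frac{P_1(kr-i)}{P_1(kr)},\qquad\kappa_k^-=\sum_{i=1}^ki\,\frac{P_2(2k-i)}{P_2(2k)},
\]
\[
P_1(d)=\binom{d+p}p+\binom{d+r-1}p,\qquad P_2(d)=\binom{d+a}a\binom{k+b}b+\binom{d+1}a\binom kb .
\]
Here $P_1(d)=h^0(V_1,dH_1)$ and $P_2(d)=h^0(W,dH_2+kH_3)$. Since $\dim R_{k,0}$ has degree $n-1$, it suffices to show that $\kappa_k^+-\kappa_k^-$ is bounded and has negative upper limit. Put $h=k+\frac12$. In this proof the terms $O(1)$ are independent of $b$.

First, for $d\geq0$,
\[
\sum_{i=1}^di\binom{d-i+p}p=\binom{d+p+1}{p+2}=\frac{d(d+p+1)}{(p+1)(p+2)}\binom{d+p}p .
\]
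So $(p+1)(p+2)\kappa_k^+$ is a mean of $kr(kr+p+1)$ and $(kr+r-p-1)(kr+r)$, with weights $\frac12+O(1/k)$. By (\ref{pell}),
\begin{equation}\label{plus}
\kappa_k^+=\kappa h^2+O(1).
\end{equation}

Next put $q_+(i)=\binom{2k-i+a}a$, $q_-(i)=\binom{2k-i+1}a$ and $\eta_\pm=2h\pm\frac{a-1}2$. Uniformly for $0\leq i\leq k$ we have
\[
a!\,q_\pm(i)=(\eta_\pm-i)^a\big(1+O(k^{-2})\big).
\]
The midpoint rule gives
\[
T_\pm:=\sum_{i=1}^ki\,\frac{q_\pm(i)}{q_\pm(0)}=h^2\Phi(\eta_\pm/h)+O(1)=\kappa h^2\pm\frac{a-1}2\Phi'(2)h+O(1).
\]
Now $\kappa_k^-=(T_++\rho_kT_-)/(1+\rho_k)$, where, for fixed $b$,
\[
\rho_k=\frac{q_-(0)\binom kb}{q_+(0)\binom{k+b}b}=1-\frac{b^2+a(a-1)/2}k+o(k^{-1}).
\]
Consequently
\[
\kappa_k^-=\frac{T_++T_-}2+\frac{1-\rho_k}{2(1+\rho_k)}(T_+-T_-)=\kappa h^2+\frac{a-1}4\Phi'(2)\,b^2+O(1)+o(1).
\]
Since $\Phi'(2)>0$, comparison with (\ref{plus}) proves the lemma. q.e.d.
\vspace{2mm}

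We fix such an integer $b$ from now on.

\subsection{Divisors of basis type}

In this subsection $Z$ is either $X$ or $X_0$. Let $R''\subset R_k$ be the subspace of sections vanishing to order at least $k$ along $E$. It is spanned by the sections (\ref{sections}) with $i\geq0$. Put $N''=\dim R''$ and $N'=N-N''$.

As $i/k\to y$, the ratio $\dim R_{k,i}/\dim R_{k,0}$ tends to $(1+y/2)^a$ on $[-1,0]$, and to $(1-y/r)^p$ on $[0,r]$. The integrals of these two functions are
\[
m'=\frac2{a+1}(1-2^{-a-1}),\qquad m''=\frac r{p+1}.
\]
By (\ref{pell}) both are within one percent of $2/(a+1)$. Hence $N'/N$ and $N''/N$ have limits greater than $2/5$. The mean value of $i/k$ over the sections (\ref{sections}) with $i<0$ tends to $-\kappa/m'$. Over those with $i\geq0$ it tends to $\kappa/m''$. We fix rational numbers $1<\gamma<\gamma'<3/2$ with
\begin{equation}\label{gamma}
\gamma'(1-\kappa/m')<1,\qquad\gamma'(r-\kappa/m'')<r .
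\end{equation}

The first estimate says that $Z$ is very stable away from $E$ and $\Sing Z$.

\begin{lemma}\label{room}
Let $k$ be large, and let $s_1,\dots,s_l\in R_k$ be linearly independent, with $l\geq N/3$. Then $(Z,\frac3{2kl}\sum\dv s_j)$ is KLT outside $E\cup\Sing Z$. \fbox{}
\end{lemma}

\noindent{\em Proof}. Let $v$ be a valuation whose centre is not contained in $E\cup\Sing Z$. Consider the morphism $\pi:Z\to\PP=\PP^{p+1}\times\PP^a\times\PP^b$, which has degree four. Let $\bar v$ be the restriction of $v$ to the function field of $\PP$.

The divisor $G$ is smooth and lies in the smooth locus of $Z$, so $v(G)\leq A_Z(v)$. Hence $A_{Y_\tau\times W}(v)\leq2A_Z(v)$. The branch divisor of $Y_\tau\times W\to\PP$ has normal crossings at the generic point of the centre of $\bar v$, and the ramification index is two. Hence $A_\PP(\bar v)\leq2A_{Y_\tau\times W}(v)$.

By the toric formula \cite[Section 7]{BJ} and (\ref{pell}),
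\[
\delta(\PP,M)=\min\Big(\frac{p+2}r,\frac{a+1}2,b+1\Big)=\frac{a+1}2 .
\]
So the invariant $\bar S$ of $\bar v$ with respect to $M$ satisfies $\bar S\leq8A_Z(v)/(a+1)$.

Let $g(s)$ be the asymptotic proportion of $R_k$ on which $v\geq ks$. Define $\bar g(s)$ in the same way for $\bar v$ and $H^0(\PP,kM)$. Then $S(v)=\int_0^\infty g$ and $\bar S=\int_0^\infty\bar g$. The subspace $e^k\pi^*H^0(\PP,kM)$ has asymptotically one quarter of the dimension of $R''$, hence at least one tenth of the dimension of $R_k$. On this subspace $v$ agrees with $\bar v$. Comparing codimensions, we get
\[
1-g\geq\tfrac1{10}(1-\bar g).
\]
Since $\bar g(2\bar S)\leq1/2$, it follows that $g(2\bar S)\leq19/20$.

The function $g^{1/n}$ is concave on its support \cite[Section 2]{BJ}, and $g(0)=1$. Therefore $g(s)\leq e^{-s/40\bar S}$ for $s\geq2\bar S$. This gives $S(v)\leq42\bar S$. By \cite[Corollary 3.6]{BJ}, for large $k$ we have $S_k(v)\leq2S(v)$ for all $v$ simultaneously. Thus
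\[
\frac1{kl}\sum_jv(s_j)\leq3S_k(v)\leq\frac{2016}{a+1}A_Z(v)<\frac12A_Z(v).\quad\text{q.e.d.}
\]

Along $E$ and $\Sing X_0$ we use the method of Abban-Zhuang \cite{AZ}.

\begin{lemma}\label{split}
Let $k$ be large. Let $s_1,\dots,s_N$ be a basis of $R_k$ whose last $N''$ elements span $R''$. Put
\[
\Gamma'=\frac1{kN'}\sum_{j\leq N'}\dv s_j,\qquad\Gamma''=\frac1{kN''}\sum_{j>N'}\dv s_j .
\]
Then $(Z,\gamma'\Gamma')$ is KLT outside $\Sing Z$, and $(Z,\gamma'\Gamma'')$ is KLT outside $E$. \fbox{}
\end{lemma}

\noindent{\em Proof}. By Lemma \ref{room} it remains to treat $\Gamma'$ along $E$, and $\Gamma''$ along $\Sing X_0$.

Let $v$ be centred in $E$. For each $\lambda$, the number of $j\leq N'$ with $v(s_j)\geq\lambda$ is at most the dimension of the image of $\{v\geq\lambda\}$ in $R_k/R''$. Equality holds for a basis compatible with $v$ and $\ord_E$. So in bounding $v(\Gamma')$ we may assume that the basis is compatible with both.

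Write $\Gamma'=c_kE+\Theta$, where $\Theta$ does not contain $E$. Then $c_k\to1-\kappa/m'$. Moreover $\Theta|_E=\frac1{kN'}\sum\dv\sigma$, where $\sigma$ runs over certain bases of the $R_{k,i}$ with $i<0$. Consider the corresponding sections (\ref{sections}) on $X_0$. The open set $\{ee'\neq0\}\subset X_0$ is a $\C^*$-bundle over $V$, disjoint from $E\cup\Sing X_0$. On it the divisors of these sections are the pullbacks of the divisors $\dv\sigma$. So Lemma \ref{room} for $X_0$ shows that $(E,\frac32\Theta|_E)$ is KLT.

By inversion of adjunction $(Z,E+\frac32\Theta)$ is PLT near $E$. Since $\gamma'c_k<1$ by (\ref{gamma}), we get $\gamma'v(\Gamma')<A(v)$.

Now let $v$ be centred in $\Sing X_0$. The standard resolution of the cone gives a resolution of $X_0$. Its exceptional divisor $F$ is isomorphic to $V$ and has log discrepancy $r$. A section (\ref{sections}) with $i\geq0$ vanishes to order $kr-i$ along $F$. As before we may assume that the basis of $R''$ is compatible with $v$ and $\ord_F$.

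The pullback of $\Gamma''$ is then $c_k'F+\Theta'$, with $c_k'\to r-\kappa/m''$. Here $\Theta'|_F=\frac1{kN''}\sum\dv\sigma$, where $\sigma$ runs over bases of the $R_{k,i}$ with $i\geq0$. We apply Lemma \ref{room} on $\{y_0\neq0\}\setminus\Sing X_0$, which is again a $\C^*$-bundle over $V$. It shows that $(F,\frac32\Theta'|_F)$ is KLT.

The crepant pullback of $(X_0,\gamma'\Gamma'')$ has boundary $(1-r+\gamma'c_k')F+\gamma'\Theta'$. By (\ref{gamma}) the coefficient of $F$ is less than one. Inversion of adjunction gives $\gamma'v(\Gamma'')<A(v)$. q.e.d.

\begin{corollary}\label{gap}
Let $k$ be large and let $x\in Z^N$. Suppose that $x_i\notin\Sing Z$ for $i\leq N'$, and $x_i\notin E$ for $i>N'$. Then $(Z^N,\frac\gamma k\dv D_k)$ is KLT at $x$. \fbox{}
\end{corollary}

\noindent{\em Proof}. Given a complete flag, choose a basis $s_j\in F_j$ compatible with the flag and with $R''$. Put $J_2=\{j:s_j\in R''\}$, and let $J_1$ be its complement. By Lemma \ref{split}, the hypothesis of Theorem \ref{crit} holds with $I_1=\{1,\dots,N'\}$. q.e.d.

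\section{Proof of Theorem \ref{main}}

\subsection{Nonexistence of K\"ahler-Einstein metrics}

By Lemma \ref{weight} there is $c_0>0$ with
\begin{equation}\label{exp}
\frac{w_k}{kN}=-c_0k^{-2}+O(k^{-3}).
\end{equation}
There is no term of order $k^{-1}$, so the Donaldson-Futaki invariant of $\mathcal X$ vanishes. The normal test configuration $\mathcal X$ is not a product, because $X_0$ is singular. Hence $X$ is not K-polystable. A K\"ahler-Einstein Fano manifold is K-polystable \cite{B4}, so (1) follows.

\subsection{Computation of the thresholds}

Put $\gamma^*=(1+w_k/kN)^{-1}$. By (\ref{SE}) and \cite{FO} we have $\gamma_k\leq\delta_k\leq\gamma^*$. Take $k$ so large that Corollary \ref{gap} holds for both $X$ and $X_0$, and that $1<\gamma^*<\gamma$. In view of (\ref{exp}), it remains to prove that
\begin{equation}\label{goal}
A(v)\geq\frac{\gamma^*}k\,v(D_k)
\end{equation}
for every valuation $v$ on $X^N$.

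Let $\lambda_i$ be the value of $v$ on the pullback of $E$ from the $i$-th factor. Since $\dv D_k$ is symmetric, we may assume $\lambda_1\geq\cdots\geq\lambda_N$. Put $\lambda=\lambda_{N'}$.

If $\lambda=0$, then a general point $x$ of the centre of $v$ has $x_i\notin E$ for $i>N'$. In this case (\ref{goal}) follows from Corollary \ref{gap} for $Z=X$.

Suppose that $\lambda>0$. Extend $v$ to $X^N\times\C$ by
\[
\tilde v\Big(\sum_jf_j\tau^j\Big)=\min_j\big(v(f_j)+j\lambda\big).
\]
Let $\mathcal X^N$ be the $N$-fold fibre product over $\C$. It is birational to $X^N\times\C$, and the centre of $\tilde v$ on it lies in $X_0^N$. Denote by $\tilde A$ the log discrepancy of $\tilde v$ with respect to the pair $(\mathcal X^N,X_0^N)$. Let $\mathcal D$ be the Slater determinant of the sections (\ref{sections}) on $\mathcal X^N$. By Lemma \ref{basis} it restricts to the Slater determinant of $X_0$, and $\mathcal D=\tau^{-w_k}D_k$.

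We first locate the centre of $\tilde v$. On the $i$-th factor choose a coordinate $z$ of $\PP^a$ which does not vanish identically on the centre. The rational function $ez/e'$ on $\mathcal X$ is $\tau^{-1}$ times the same function on $X$. Hence on this factor
\[
\tilde v(e)-\tilde v(e')=\lambda_i-v(e')-\lambda .
\]
On each of $X$ and $\mathcal X$, at most one of $e$ and $e'$ has positive value. If $i\leq N'$, then $\lambda_i\geq\lambda>0$ and $v(e')=0$, so $\tilde v(e')=0$. If $i>N'$, then the right hand side is nonpositive, so $\tilde v(e)=0$.

Since $\Sing X_0\subset\{e'=0\}$, a general point of the centre of $\tilde v$ satisfies the hypothesis of Corollary \ref{gap} for $Z=X_0$. By inversion of adjunction,
\begin{equation}\label{ioa}
\tilde A\geq\frac{\gamma^*}k\,\tilde v(\mathcal D).
\end{equation}

Next we compare the two models. Let $s\neq0$ be a section of $-kK_{X^N}$, and suppose that $\tau^{-j}s$ extends to a section $\tilde s$ of $-kK_{\mathcal X^N/\C}$. The pluricanonical form $\tilde s^{-1}(d\tau/\tau)^k$ defines crepant pairs
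\[
\Big(\mathcal X^N,\ X_0^N+\tfrac1k\dv\tilde s\Big)\quad\text{and}\quad\Big(X^N\times\C,\ \tfrac1k\dv s+\big(1-\tfrac jk\big)\{\tau=0\}\Big).
\]
Computing the log discrepancy of $\tilde v$ on both, we obtain
\begin{equation}\label{crepant}
\tilde A-\frac1k\tilde v(\tilde s)=A(v)-\frac1kv(s)+\frac{j\lambda}k .
\end{equation}

We use this twice. Since $kL$ is base point free, some exterior product $s=s_1\boxtimes\cdots\boxtimes s_N$ of sections (\ref{sections}) has $v(s)=0$. For it $j\geq-kN$, so (\ref{crepant}) gives
\[
\tilde A\geq A(v)-N\lambda .
\]
Now take $s=D_k$ and $j=w_k$. By (\ref{crepant}), (\ref{ioa}) and $\gamma^*>1$,
\[
A(v)-\frac1kv(D_k)+\frac{w_k\lambda}k\geq\Big(1-\frac1{\gamma^*}\Big)\tilde A\geq\Big(1-\frac1{\gamma^*}\Big)\big(A(v)-N\lambda\big).
\]
Since $1-1/\gamma^*=-w_k/kN$, the terms containing $\lambda$ cancel. What remains is (\ref{goal}). This completes the proof of Theorem \ref{main}. q.e.d.

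\end{document}
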